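# A Witness Polynomial for Decoding Every Low-Rate Linear Code in Subexponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study noisy linear equations over $\mathbb F_2$ in $n$ unknowns when the coefficient matrix is arbitrary and the number of equations is barely superlinear. Our tool is a nonnegative polynomial in the right-hand side. Its mean is tiny, yet it is large whenever the equations have a good approximate solution. We construct it deterministically in subexponential time. At fixed noise level and accuracy, it has three consequences, each in time $2^{o(n)}$ times a polynomial in the input length:

- Every binary linear code of dimension $n$ and vanishing rate can be decoded from random errors, up to an arbitrarily small fraction of symbols. Decoding is exact if the code has constant relative distance.
- Parities can be agnostically learned under every distribution from $nL$ examples, where $L\to\infty$ arbitrarily slowly. Order $n$ examples are necessary.
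- For every such code, a word at relative distance $\frac12-\varepsilon$ from all codewords can be found deterministically.

With $n^{1+c}$ equations the time is $2^{O(n/\log\log n)}$, the bound Lyubashevsky obtained for uniformly random equations.

## 1 Introduction

A noisy system of linear equations over $\mathbb F_2$ has several readings. In coding theory it is a corrupted codeword, and we want the message. In learning theory it is a sample labeled by a noisy parity, and we want to predict new labels. In the remote point problem only the matrix is given, and we want a right-hand side that no assignment comes close to satisfying. With $n$ unknowns, each task can be done in time about $2^n$ by enumerating the assignments.

Blum, Kalai and Wasserman [3] beat enumeration by adding equations that agree on a block of coefficients. They consume $2^{O(n/\log n)}$ equations. Lyubashevsky [16] reduced this to $n^{1+c}$, in time $2^{O(n/\log\log n)}$, by treating sums of the given equations as fresh samples. His argument needs a random matrix. Two obstacles appear when the matrix is arbitrary and short:

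1. *Structure.* Sums of a few rows can be far from uniform. Equations that agree on a block may do so because they were built from the same rows, and adding them then yields $0=0$.
2. *Scarcity.* The general conversion of a test for correlation into a predictor cubes the number of equations [15]. A code of length $n^2$ cannot afford this.

We remove both obstacles with one object.

### 1.1 The Witness Polynomial

Write $\chi_u(v)=(-1)^{\langle u,v\rangle}$. For rows $v_1,\dots,v_m\in\mathbb F_2^n$ and signs $b\in\{\pm1\}^m$, put

$$\operatorname{cor}(b)=\max_{u\in\mathbb F_2^n}\Big|\frac1m\sum_{i=1}^m b_i\chi_u(v_i)\Big|.$$

**Definition 1.** A multilinear polynomial $\Phi$ is a *$(\rho,G)$-witness* for $v_1,\dots,v_m$ if

- **(W1)** $\Phi(b)\ge0$ for all $b\in\{\pm1\}^m$;
- **(W2)** the mean of $\Phi$ over $\{\pm1\}^m$ is at most $2^{-7G}$;
- **(W3)** $\Phi(b)\ge2^{-5G}$ whenever $\operatorname{cor}(b)\ge\rho$.

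A witness with few monomials is useful in two ways.

- It can be *minimized*. Fixing signs one at a time leads to a word on which $\Phi$ is at most its mean, and (W3) certifies that this word is far from the code.
- It can be *bet on*. After normalization, it is a probability distribution that favors every correlated word by about $2G$ bits. Predicting signs one at a time therefore has average advantage of order $G/m$.

Our first contribution is a deterministic construction of a witness for arbitrary rows, in which $m/G$ can be kept independent of $n$ (Theorem 1). Our second is to derive from it a remote point algorithm (Theorem 2), an agnostic learner (Theorem 3) and a decoder (Theorem 4). At fixed accuracy, all three have the following tradeoff, up to polynomial factors in the input length. Here $c\in(0,1)$ is any constant.

| Code length or sample size | Time |
|---|---|
| $nL$, with $L$ a large constant or slowly growing | $2^{O(n/\log\log L)}$ |
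| $n^{1+c}$ | $2^{O(n/\log\log n)}$ |
| $2^{n^c}$ | $2^{O(n/\log n)}$ |

### 1.2 Relation to Prior Work

*Decoding.* Beyond [3, 16], Kopparty and Saraf [13] list decode from adversarial errors in subexponential time, provided that all nonzero codewords are nearly balanced. This covers random codes of inverse polynomial rate. A recent preprint [21] gives subexponential algorithms for codes with sparse parity checks or sparse generators. We assume neither balance nor sparsity.

*Learning.* Feldman, Gopalan, Khot and Ponnuswami [8] learn parities agnostically under the uniform distribution. Kalai, Mansour and Verbin [12] do so under every distribution, with time and sample size $2^{O(n/\log n)}$. Esfandiari and Hajiaghayi [6] treat a richer family of real-frequency exponentials on the cube. They reuse the rows of an arbitrary design through a randomized test, and their sample bound is $2^{n^{1-o(1)}}$. They ask whether subexponential time is compatible with a sample of statistical size.

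*Refutation.* The closest work is that of Kothari, Lin and Manohar [14], who strongly refute linear systems with an arbitrary matrix and random right-hand sides in subexponential time. Kothari and Livni [15] turn a refuter that reads $m$ rows into an agnostic learner using order $m^3$ examples; see also Vadhan [19]. We therefore claim no novelty for randomized refutation, or for polynomial sample size as such. However, a refuter for parities needs order $n$ rows, so this route stops at $n^3$ examples, or at rate $n^{-2}$. We reach order $n$ examples and every vanishing rate.

*Remote points.* Alon, Panigrahy and Yekhanin [1] introduced this problem. For a code of length $N$ and dimension $n\le N/2$, they find a point at distance $\Omega(N\log n/n)$ in deterministic polynomial time; see Volk [20] for recent work. To our knowledge, no deterministic algorithm running in time $2^{o(n)}\operatorname{poly}(N)$ was known to reach constant relative distance at every vanishing rate.

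Several ingredients are borrowed.

- Block elimination is from [3], and starting from sums of rows is from [16]. That elimination tolerates arbitrary labels goes back to [12]. The squaring inequality behind it is also used in [6].
- Pairing along the edges of an expander is derandomized squaring [9, 18]. Adding two generators to obtain the properties of both appears in [10].
- Sequential prediction from a joint distribution is classical [4, Chapter 9]. Boosting by relabeling is due to Kalai and Kanade [11] and Feldman [7].
- The last stage of the decoder is Prange's information set method [17].

### 1.3 Problem Setup

Rows $v_1,\dots,v_N\in\mathbb F_2^n$ define the code $\mathcal C=\{(\chi_u(v_i))_{i\le N}:u\in\mathbb F_2^n\}$. Every binary linear code of length $N$ and dimension at most $n$ has this form. In learning, examples $(X,Y)$ are drawn independently from an arbitrary distribution on $\mathbb F_2^n\times\{\pm1\}$. Three features of our guarantees need explanation.

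- *Why are the decoder's errors random?* Repeating every coordinate lowers the rate and leaves the nearest codeword problem unchanged. Low rate alone therefore cannot help against adversarial errors.
- *Why may a few symbols be wrong?* A code of vanishing rate can contain an arbitrary code of constant rate as a direct summand on a vanishing fraction of its coordinates. Exact recovery would have to decode that summand.
- *Why is the learner improper?* A proper agnostic learner, run on the uniform distribution over the rows, would approximately solve the worst-case nearest codeword problem. We do not solve that problem. Our hypothesis takes subexponential time to evaluate.

### 1.4 Outline of Paper

- Section 2 develops the ingredients of the witness.
- Section 3 gives the construction.
- Sections 4, 5 and 6 treat remote points, learning and decoding.
- Appendices A–D contain the proofs.

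**Notation.** We write $\operatorname{dist}$ for relative Hamming distance, $\operatorname{err}(h)=\mathbb P(h(X)\ne Y)$, and $\operatorname{sgn}(0)=1$. If $g=\sum_u\hat g(u)\chi_u$, then $\|\hat g\|_1=\sum_u|\hat g(u)|$. For a tuple $\omega$ of indices, $b^\omega=\prod_l b_{\omega_l}$ and $v(\omega)=\sum_l v_{\omega_l}$. Lists are multisets, and repeated entries count as different elements. All implicit constants are absolute. Randomized algorithms may flip coins of rational bias.

## 2 Designing the Witness

The witness will be an average of monomials $b^\omega$ over tuples with $v(\omega)=0$. Such a monomial is unchanged when $b$ is multiplied by a codeword, so we can analyze it as though the best codeword were the all-ones word.

### 2.1 Pairing without Losing Correlation

To clear a block of coordinates, we group tuples by their sum on that block and concatenate pairs within each group. Taking all pairs would square the length of the list. We use the edges of a sparse graph instead.

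**Fact 1.** There is a constant $c_0$ with the following property. For all $\nu\ge1$ and $\lambda\in(0,\frac12]$, one can construct in deterministic time $\operatorname{poly}(\nu/\lambda)$ a regular undirected multigraph $X(\nu,\lambda)$ on $\nu$ vertices, with loops allowed. Its degree is at most $\lambda^{-c_0}$ and does not depend on $\nu$. Its normalized adjacency matrix $A$ has all eigenvalues on $\mathbf 1^\perp$ in $[0,\lambda]$.

To obtain these graphs, take explicit constant-degree expanders of every size [5, Lemma 2.1], add loops to make the walk lazy, and take a power. For real functions on the vertices, with the uniform probability measure, we get

$$\langle f,Af\rangle\ge(\mathbb Ef)^2,\qquad |\langle f,Ag\rangle-\mathbb Ef\,\mathbb Eg|\le\lambda\|f\|_2\|g\|_2. \tag{1}$$

The first inequality has no error term and will give (W1) and (W3). The second will give (W2).

### 2.2 The Cancellation Problem

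A tuple in which every index occurs an even number of times contributes the constant $1$. Property (W2) says that such tuples are very rare, although the groups are dictated by an arbitrary matrix.

We arrange that each position of a starting tuple draws from its own set of $q$ rows. A starting tuple is then a word in $\mathbb F_q^k$. After $t$ rounds, a tuple consists of $2^t$ such words. It cancels completely only if the first word agrees with another in at least $s=k/2^t$ positions. To make this rare, $q^s$ must exceed the number of groups. But then the full list $\mathbb F_q^k$, of size $(q^s)^{2^t}$, is far too long.

### 2.3 A Short Starting List

The following list has the two properties of $\mathbb F_q^k$ that we need.

**Lemma 1.** Let $s\le k$ be powers of two, let $q$ be a prime with $q^s\ge2^k$, and let $\alpha\in(0,\frac12]$. In deterministic time $\operatorname{poly}(q^s,\alpha^{-k})$ one can construct a list $\mathcal S$ of words in $\mathbb F_q^k$ such that, for uniform $\sigma\in\mathcal S$:

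(a) any $s$ coordinates of $\sigma$ are uniform on $\mathbb F_q^s$;

(b) $\mathbb E\prod_{l=1}^k f_l(\sigma_l)\ge(\alpha/2)^k$ whenever $f_1,\dots,f_k:\mathbb F_q\to[-1,1]$ all have mean at least $\alpha$.

The proof is in Appendix A.1.

## 3 The Witness Algorithm

Fix integers $n,t,a\ge1$ and put $\rho=2^{-a}$. Let $s\ge1$ be the least power of two with $a4^ts\ge n/t^2$, and let $q$ be the least prime with $q\ge2^{(t+8)a4^t}$. Set

$$k=2^ts,\quad G=a4^ts,\quad \alpha=\rho/2,\quad p=k/\alpha,\quad \lambda=2^{-8G},\quad m=pq. \tag{2}$$

Identify the $m$ row indices with $[p]\times\mathbb F_q$, and call each set $\{j\}\times\mathbb F_q$ a *part*. Split the $n$ coordinates into $t$ blocks of size at most $\lceil n/t\rceil$.

> **Algorithm 1: Constructing a witness**
>
> 1. Construct the list $\mathcal S$ of Lemma 1.
> 2. For every $J=\{j_1<\dots<j_k\}\subseteq[p]$:
>    - Let $\mathcal L_0$ list the tuples $((j_1,\sigma_1),\dots,(j_k,\sigma_k))$ for $\sigma\in\mathcal S$.
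>    - For $r=1,\dots,t$, partition $\mathcal L_{r-1}$ into cells according to the value of $v(\omega)$ on block $r$. Place the graph $X(|\Gamma|,\lambda)$ on each cell $\Gamma$. Let $\mathcal L_r$ list the concatenations $\omega\omega'$ over all directed edges $(\omega,\omega')$, with multiplicity.
>    - Let $\Phi_J(b)$ be the average of $b^\omega$ over $\omega\in\mathcal L_t$.
> 3. Output the average $\Phi$ of the $\Phi_J$, reduced using $b_i^2=1$.

**Theorem 1.** For all $v_1,\dots,v_m\in\mathbb F_2^n$, Algorithm 1 deterministically outputs a $(\rho,G)$-witness in time $2^{O(n/t)}\operatorname{poly}(m)$. The parameters satisfy

$$4\le G\le\frac{2n}{t^2}+a4^t,\qquad \frac{4}{\rho^2}\le\frac mG\le\rho^{-40^t}. \tag{3}$$

The proof is in Appendix A.2.

**Remark.** The correlation of $b$ with a codeword may be concentrated on a few parts. This is why we average over $J$. One good choice of $J$ suffices, because every other $\Phi_J$ is nonnegative.

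**Remark.** By Markov's inequality, all but a $2^{-2G}$ fraction of words satisfy $\Phi(b)<2^{-5G}$, which certifies $\operatorname{cor}(b)<\rho$. So Algorithm 1 also gives a deterministic strong refutation algorithm.

In the remaining theorems, $C$ is a sufficiently large absolute constant and $t\ge1$ is any integer.

## 4 Finding Remote Points

**Theorem 2.** Let $\varepsilon\in(0,\frac12]$ and $N\ge n\,\varepsilon^{-C^t}$. Given any binary linear code of length $N$ and dimension at most $n$, a deterministic algorithm finds a word at relative distance at least $\frac12-\varepsilon$ from every codeword, in time $2^{O(n/t)}\operatorname{poly}(N)$.

The proof, by conditional expectations, is in Appendix B.

## 5 Learning from Few Examples

### 5.1 From a Witness to a Predictor

Let $\Phi=\sum_T\hat\Phi(T)b^T$ be the output of Algorithm 1 on rows $x_1,\dots,x_m$. Put $\tau=2^{-7G}$ and define

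$$Q_i(b)=\tau+\sum_{T\subseteq[i]}\hat\Phi(T)b^T,\qquad f_i=\frac1{Q_{i-1}(b)}\sum_{T:\ \max T=i}\hat\Phi(T)\,b^{T\setminus\{i\}}. \tag{4}$$

The number $f_i$ depends on all the rows but only on the signs $b_1,\dots,b_{i-1}$.

> **Algorithm 2: Weak prediction**
>
> Draw $m$ examples $(x_j,y_j)$ and a uniform index $i\in[m]$. Output the function $h$ whose value at $x$ is $f_i$, computed with $x$ in place of $x_i$ and with signs $y_1,\dots,y_{i-1}$.

**Proposition 1.** The function $h$ takes values in $[-1,1]$. If $|\mathbb E\,Y\chi_u(X)|\ge2\rho$ for some $u$, then $\mathbb E\,Yh(X)\ge G/m$. This expectation is over the training examples, the index and a fresh example.

The proof is in Appendix C.1.

**Remark.** A hybrid argument guarantees advantage of order $1/m$, and boosting then multiplies the sample size by order $m^2$. By (3), our advantage $G/m$ is bounded below independently of $n$. This is why the sample size stays linear.

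### 5.2 Agnostic Learning

**Theorem 3.** Let $\varepsilon,\delta\in(0,\frac12]$. There is an algorithm that uses at most

$$m_1=n\,\varepsilon^{-C^t}\log_2(1/\delta)$$

examples and outputs a function $H:\mathbb F_2^n\to\{\pm1\}$. Training and each evaluation of $H$ take time $2^{O(n/t)}\operatorname{poly}(m_1)$. For every distribution, the following holds with probability at least $1-\delta$. For all $W\ge1$, all real $g$ with $\|\hat g\|_1\le W$, and all $c:\mathbb F_2^n\to\{\pm1\}$,

$$\operatorname{err}(H)\le\operatorname{err}(c)+\tfrac12\mathbb E|c(X)-g(X)|+\varepsilon W, \tag{5}$$

$$\operatorname{err}(H)\le\mathbb E\,(1-Yg(X))_++\varepsilon W. \tag{6}$$

In particular, $\operatorname{err}(H)\le\min_u\operatorname{err}(\chi_u)+\varepsilon$.

The proof is in Appendix C.2.

**Remark.** Parities have VC dimension $n$, so at small fixed accuracy every learner needs $\Omega(n)$ examples [2]. Theorem 3 matches this order in time $2^{\kappa n}$ for every fixed $\kappa>0$. Letting $t$ grow slowly gives time $2^{o(n)}$, at the cost of an arbitrarily slowly growing factor in the sample size.

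**Corollary 1.** Decision trees with $M$ leaves and parity tests are agnostically learnable under every distribution. Unions of $M$ affine subspaces, including $M$-term DNF formulas, are PAC learnable under every distribution. In both cases $n(M/\varepsilon)^{2^{O(t)}}\log(1/\delta)$ examples suffice, and the time is $2^{O(n/t)}$ times a polynomial in this number.

The proof is in Appendix C.3.

## 6 Decoding Random Errors

**Theorem 4.** Let $\beta\in(0,1]$, $\zeta\in(0,\frac12]$ and $N\ge n(\beta\zeta)^{-C^t}$. Let $\mathcal C$ be any binary linear code of length $N$ and dimension at most $n$, and let $c\in\mathcal C$. Suppose that $b$ is obtained from $c$ by flipping coordinates independently, each with probability at most $(1-\beta)/2$.

Given $b$ and a generator matrix, a randomized algorithm runs in time $2^{O(n/t)}\operatorname{poly}(N)$ and, with probability at least $1-2^{-n}$, outputs a codeword $\hat c$ with $\operatorname{dist}(\hat c,c)\le\zeta$. If the relative minimum distance of $\mathcal C$ exceeds $\zeta$, then $\hat c=c$ on this event.

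The proof is in Appendix D.

**Remark.** The decoder trains the learner on a small fraction of the coordinates. The hypothesis cannot have fitted the noise on the other coordinates, so it predicts the transmitted symbols there. Thus the sample size of Theorem 3 determines the rate in Theorem 4.

## 7 Conclusions

Subexponential decoding from random errors needs nothing from a linear code beyond vanishing rate. The same polynomial gives a learner of nearly optimal sample size and a deterministic construction of remote points.

We have not improved the running time for uniformly random equations. We also answer the sample-size question of [6] only for parities. For arbitrary real frequencies, where coordinates grow under elimination, it is not resolved here.

## Appendix A: Constructing the Witness

### A.1 Proof of Lemma 1

*A list satisfying (b).* Put $\alpha_j=2(\alpha/2)^{2^j}$, so that $\alpha_0=\alpha$ and $\alpha_{j+1}=\alpha_j^2/2$. Let $\mathcal R_0=\mathbb F_q$. Let $\mathcal R_{j+1}$ list the concatenations along the directed edges of $X(|\mathcal R_j|,\alpha_{j+1})$.

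We claim that any product of $2^j$ functions as in (b), one for each coordinate, has mean at least $\alpha_j$ over $\mathcal R_j$. This is clear for $j=0$. For the inductive step, the products over the two halves are bounded by one and have means at least $\alpha_j$. By (1), their product has mean at least $\alpha_j^2-\alpha_{j+1}=\alpha_{j+1}$.

So $\mathcal R=\mathcal R_{\log_2k}$ satisfies (b). Its size is at most

$$q\prod_{j=1}^{\log_2k}\alpha_j^{-c_0}\le q(2/\alpha)^{2c_0k}.$$

*A list satisfying (a).* Choose $g_1,\dots,g_k\in\mathbb F_q^{2s}$ greedily, each outside the span of every set of at most $s-1$ earlier vectors. At most $2^kq^{s-1}<q^{2s}$ vectors are forbidden at any step. The choice is therefore possible and takes time $\operatorname{poly}(q^s)$.

Any $s$ of the $g_l$ are linearly independent. Hence, for uniform $\xi\in\mathbb F_q^{2s}$, any $s$ coordinates of $z(\xi)=(\langle g_l,\xi\rangle)_{l\le k}$ are uniform.

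*Their sum.* Let $\mathcal S$ list $w+z(\xi)$ over all $w\in\mathcal R$ and $\xi\in\mathbb F_q^{2s}$. Conditioning on $w$ proves (a). Conditioning on $\xi$ proves (b), since translating the argument of $f_l$ preserves its mean. ∎

### A.2 Proof of Theorem 1

*Parameters.* Bertrand's postulate gives $q\le2^{(t+8)a4^t+1}$. From (2) we obtain

$$2^{(t+8)G}\le q^s\le2^{(t+9)G},\qquad ak\le G/2,\qquad k+t+1\le G,\qquad\lceil n/t\rceil\le tG. \tag{7}$$

In particular $q^s\ge2^k$, so Lemma 1 applies. The bounds on $G$ in (3) follow from the choice of $s$. Moreover,

$$\frac mG=\frac{2^{a+1}q}{a2^t}\le2^{(t+9)a4^t}\le\rho^{-40^t},$$

and $m/G\ge4/\rho^2$ because $q\ge2^{9a4^t}$. The number of sets $J$ is

$$\binom pk\le(e/\alpha)^k\le2^{4ak}\le2^{2G}. \tag{8}$$

*Running time.* Lemma 1 takes time $2^{O(tG)}$. Each of the $t$ rounds multiplies the length of the list by at most $\lambda^{-c_0}=2^{8c_0G}$. With (8), the total time is $2^{O(tG)}$. Finally, $tG\le2n/t+ta4^t$ and $2^{ta4^t}\le q\le m$.

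*Structure of the lists.* Fix $J$. By induction, $v(\omega)$ vanishes on the first $r$ blocks for every $\omega\in\mathcal L_r$.

All cells carry graphs of the same degree. So a uniform element of $\mathcal L_r$ is obtained by choosing a cell $\Gamma$ with probability $\pi_\Gamma=|\Gamma|/|\mathcal L_{r-1}|$ and then a uniform directed edge in it. Each of its halves is uniform on $\mathcal L_{r-1}$. An element of $\mathcal L_r$ consists of $2^r$ elements of $\mathcal L_0$, which we call its *leaves*. Every leaf of a uniform element is uniform on $\mathcal L_0$.

*Proof of (W1).* Fix $b$ and $u$, and put $e_i=b_i\chi_u(v_i)$. Let $\mu_r$ be the mean of $e^\omega$ over $\mathcal L_r$. The first inequality in (1), followed by Jensen's inequality, gives

$$\mu_r\ge\sum_\Gamma\pi_\Gamma\big(\mathbb E[e^\omega\mid\omega\in\Gamma]\big)^2\ge\mu_{r-1}^2.$$

For $\omega\in\mathcal L_t$ we have $v(\omega)=0$, so $e^\omega=b^\omega$. Therefore

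$$\Phi_J(b)=\mu_t\ge\mu_0^{2^t}\ge0. \tag{9}$$

*Proof of (W3).* Choose $u$ so that the mean of $e$ has absolute value at least $\rho$. All tuples have even length, so replacing $e$ by $-e$ changes no monomial. We may thus assume that the mean is at least $\rho=2\alpha$.

At least $\alpha p=k$ parts then have mean at least $\alpha$, since otherwise the overall mean would be less than $2\alpha$. Let $J$ consist of $k$ such parts. Lemma 1(b) gives $\mu_0\ge(\alpha/2)^k$, and (9) gives

$$\Phi_J(b)\ge2^{-(a+2)4^ts}\ge2^{-3G}.$$

The other summands are nonnegative, so (8) yields $\Phi(b)\ge2^{-5G}$.

*Proof of (W2).* Fix $J$. The mean of $\Phi_J$ is the probability that every index occurs an even number of times in a uniform $\omega\in\mathcal L_t$.

Regard each leaf as a word in $\mathbb F_q^k$. Different positions use disjoint parts. So on this event, each symbol of the first leaf recurs at the same position in another leaf. Hence some leaf $i\in\{2,\dots,2^t\}$ agrees with the first on a set $I$ of $s=k/2^t$ positions.

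Fix $i$ and $I$, and let $r$ be the least integer with $i\le2^r$. The first $2^r$ leaves form a uniform element of $\mathcal L_r$. The first leaf lies in its left half, and leaf $i$ lies in its right half.

For $\sigma\in\mathbb F_q^I$, let $E_\sigma\subseteq\mathcal L_{r-1}$ be the set of tuples whose first leaf equals $\sigma$ on $I$. Define $E'_\sigma$ in the same way using leaf $i-2^{r-1}$. Each family partitions $\mathcal L_{r-1}$, and Lemma 1(a) gives $\mathbb P(E_\sigma)=q^{-s}$. By the second inequality in (1), the probability of agreement on $I$ is at most

$$\sum_\Gamma\pi_\Gamma\sum_\sigma\Big(\mathbb P(E_\sigma\mid\Gamma)\,\mathbb P(E'_\sigma\mid\Gamma)+\lambda\sqrt{\mathbb P(E_\sigma\mid\Gamma)\,\mathbb P(E'_\sigma\mid\Gamma)}\Big).$$

Since $\pi_\Gamma\mathbb P(E_\sigma\mid\Gamma)\le q^{-s}$ and $\sum_\sigma\mathbb P(E'_\sigma\mid\Gamma)=1$, the first term contributes at most $q^{-s}$ per cell. There are at most $2^{\lceil n/t\rceil}\le2^{tG}$ cells. By Cauchy–Schwarz, the second term contributes at most $\lambda$ in total. So (7) bounds the display by

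$$2^{tG}q^{-s}+\lambda\le2\cdot2^{-8G}.$$

There are at most $2^{t+k}$ pairs $(i,I)$. The mean of $\Phi_J$ is therefore at most $2^{k+t+1-8G}\le2^{-7G}$. Averaging over $J$ finishes the proof. ∎

## Appendix B: Proof of Theorem 2

Take $\rho=2^{-a}\in(\varepsilon/2,\varepsilon]$, and let $m$ be as in (2). By (3), we have $m\le\rho N$ when $C$ is large enough. Split the rows into groups of size $m$, leaving fewer than $m$ rows over.

For each group, construct a witness $\Phi$. Its mean conditional on $b_1,\dots,b_i$ is $\sum_{T\subseteq[i]}\hat\Phi(T)b^T$, which we compute by scanning its monomials. Choose the signs in order so that this quantity never increases. The resulting word has $\Phi(b)\le2^{-7G}<2^{-5G}$. By (W3), $\operatorname{cor}(b)<\rho$ on this group.

Concatenate these words and fill the remaining coordinates arbitrarily. Every codeword has correlation at most $\rho+m/N\le2\varepsilon$ with the result, and hence relative distance at least $\frac12-\varepsilon$. ∎

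## Appendix C: Learning

### C.1 Proof of Proposition 1

The function $Q_i$ in (4) is the mean of $\tau+\Phi$ conditional on the first $i$ signs. So $Q_i\ge\tau$ by (W1), and $Q_0\le2\tau$ by (W2). By definition,

$$Q_i=Q_{i-1}(1+b_if_i).$$

Both choices of $b_i$ give a positive value, so $|f_i|<1$. Using $z\ge\ln(1+z)$ and telescoping,

$$\sum_{i=1}^mb_if_i\ge\ln\frac{\tau+\Phi(b)}{2\tau}. \tag{10}$$

The right side is always at least $-\ln2$. By (W3), it is at least $(2G-1)\ln2$ when $\operatorname{cor}(b)\ge\rho$.

Apply (10) to $m$ independent examples, with $b=y$. By Chebyshev's inequality and (3), the event $\operatorname{cor}(y)<\rho$ has probability at most $1/(m\rho^2)\le1/16$. Since $G\ge4$,

$$\sum_{i=1}^m\mathbb E\,y_if_i\ge\Big(\frac{15G}8-1\Big)\ln2\ge G.$$

The pair $(x_i,y_i)$ is independent of the other examples, and $f_i$ does not use $y_i$. So $\mathbb E\,y_if_i$ equals $\mathbb E\,Yh(X)$ conditional on the index being $i$. Averaging over $i$ proves the claim. ∎

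### C.2 Proof of Theorem 3

Take $\rho=2^{-a}\in(\varepsilon/4,\varepsilon/2]$ and put $\gamma=G/m$. By (3), $\rho^{40^t}\le\gamma\le\rho$.

*The potential.* Define

$$w(z)=\min\{1,(1-z)_+\},\qquad \psi(z)=\int_z^\infty w(z')\,dz',\qquad \Psi(F)=\mathbb E\,\psi(YF(X)).$$

Then $\Psi\ge0$ and $\Psi(0)=\frac12$. Write

$$\langle h\rangle_F=\mathbb E\big[w(YF(X))\,Yh(X)\big].$$

The function $w$ is $1$-Lipschitz, so for $|h|\le1$ and $\eta>0$,

$$\Psi(F+\eta h)\le\Psi(F)-\eta\langle h\rangle_F+\eta^2/2. \tag{11}$$

To *relabel* an example, keep its label with probability $(1+w(YF(X)))/2$ and flip it otherwise. The correlation of $h$ with the new label is $\langle h\rangle_F$.

*The algorithm.* Put

$$R_0=\lfloor16/\gamma^2\rfloor+1,\qquad R=\Big\lceil\frac2\gamma\ln\frac{2R_0}\delta\Big\rceil,\qquad V=\Big\lceil\frac{128}{\gamma^2}\ln\frac{4R_0(R+1)}\delta\Big\rceil.$$

Start from $F=0$ and perform at most $R_0$ rounds of the following.

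1. Run Algorithm 2 independently $R$ times on fresh relabeled examples. The candidates are its outputs together with $-\operatorname{sgn}F$.
2. Estimate $\langle h\rangle_F$ for every candidate using $V$ fresh examples.
3. If some estimate is at least $3\gamma/8$, replace $F$ by $F+\gamma h/4$ for that candidate. Otherwise stop.

Output $H=\operatorname{sgn}F$.

*Resources.* The number of examples is at most

$$R_0(Rm+V)\le m\,\gamma^{-O(1)}\log_2(1/\delta),$$

which is at most $m_1$ by (3) when $C$ is large enough. Each accepted output of Algorithm 2 is stored as its examples, their new labels and its index. Evaluating it takes one run of Algorithm 1. We evaluate $F$ by replaying the updates in order. All numbers are rationals of bit length $\operatorname{poly}(m_1)$, so the time bounds follow from Theorem 1.

*The good event.* Condition on the current $F$. Suppose that $|\langle\chi_u\rangle_F|\ge2\rho$ for some $u$. By Proposition 1, an output of Algorithm 2 has expected correlation at least $\gamma$. Its correlation is at most one, so it is at least $\gamma/2$ with probability at least $\gamma/2$. Hence some candidate has $\langle h\rangle_F\ge\gamma/2$, except with probability $\delta/(2R_0)$.

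By Hoeffding's inequality, all estimates in a round are accurate to within $\gamma/8$, except with probability $\delta/(2R_0)$. With probability at least $1-\delta$, neither failure occurs in any round. We work on this event.

Every accepted candidate has $\langle h\rangle_F\ge\gamma/4$. By (11), each update lowers $\Psi$ by at least $\gamma^2/32$. So there are at most $16/\gamma^2$ updates, and the algorithm stops in step 3. At that point every candidate has $\langle h\rangle_F<\gamma/2$. Consequently,

$$|\langle\chi_u\rangle_F|<2\rho\quad\text{for all }u,\qquad \langle H\rangle_F\ge-\rho. \tag{12}$$

In particular, $\langle g\rangle_F\le2\rho W$.

*The error bounds.* Abbreviate $w=w(YF(X))$. If $H(X)\ne Y$, then $w=1$. If $H(X)=Y$, then $Y(c-H)\le0$. In both cases $Y(c-H)\le wY(c-H)$. So (12) gives

$$2\big(\operatorname{err}(H)-\operatorname{err}(c)\big)\le\langle c\rangle_F-\langle H\rangle_F\le\mathbb E|c-g|+2\rho W+\rho,$$

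which implies (5). Also $w\le wYg+(1-Yg)_+$, so

$$\operatorname{err}(H)\le\mathbb Ew\le2\rho W+\mathbb E(1-Yg)_+,$$

which implies (6). Taking $c=g=\chi_u$ in (5) gives the last assertion. ∎

### C.3 Proof of Corollary 1

The indicator of a nonempty affine subspace has Fourier $\ell_1$ norm one. A tree $c$ with $M$ leaves is a signed sum of at most $M$ such indicators. Apply (5) with $g=c$ and accuracy $\varepsilon/M$.

For a union of affine subspaces $A_1,\dots,A_M$, take $g=2\sum_j\mathbf 1_{A_j}-1$. Then $Yg(X)\ge1$ and $\|\hat g\|_1\le2M+1$. Apply (6) with accuracy $\varepsilon/(2M+1)$. ∎

## Appendix D: Proof of Theorem 4

Set

$$\zeta_0=\frac{\beta\zeta}2,\qquad \eta=\frac{\zeta_0}{2t},\qquad \varepsilon=\frac{\beta\eta}4,\qquad \ell=\Big\lceil\frac{2(n+1)}{\zeta_0}\Big\rceil.$$

Let $m_1$ be the sample bound of Theorem 3 for accuracy $\varepsilon$ and $\delta=\frac12$. Note that $1/\varepsilon=16t/(\beta^2\zeta)\le(\beta\zeta)^{-6-\log_2t}$. So, with a larger constant $C$ in Theorem 4 than in Theorem 3, we have $m_1\le\varepsilon N$ and $\varepsilon^2N\ge9n$.

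*The algorithm.*

1. Run the learner $n+2$ times independently on the uniform distribution over the pairs $(v_i,b_i)$. Each run gives a word $h=(H(v_i))_{i\le N}$.
2. For each $h$, repeat the following $\lceil2(n+2)4^{\eta\ell}\rceil$ times. Sample $\ell$ coordinates independently and uniformly. Use Gaussian elimination to record a codeword that agrees with $h$ on them, if one exists.
3. Output the recorded codeword closest to $b$, or an arbitrary codeword if none was recorded.

Since $\eta\ell\le(n+1)/t+1$, the time is $2^{O(n/t)}\operatorname{poly}(N)$.

*Concentration.* For a word $h$, put

$$\Delta(h)=\frac1N\sum_ib_i(c_i-h_i)=2\big(\operatorname{dist}(h,b)-\operatorname{dist}(c,b)\big).$$

For fixed $h$, the summands are independent and lie in $[-2,2]$. A summand is zero if $h_i=c_i$, and otherwise has mean in $[2\beta,2]$. By Hoeffding's inequality and a union bound, all codewords $c'$ satisfy

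$$2\beta\operatorname{dist}(c',c)-2\varepsilon\le\Delta(c')\le2\operatorname{dist}(c',c)+2\varepsilon, \tag{13}$$

except with probability $2^{n+1}e^{-\varepsilon^2N/2}$.

Now consider one run of the learner, and draw its at most $m_1$ sample indices in advance. Condition on these indices, on the values of $b$ at them, and on the learner's coins. This fixes $h$ and leaves the noise on the other coordinates independent. Each sampled coordinate contributes at least $-2\ge2\beta-4$ to the sum. Hence, except with probability $e^{-\varepsilon^2N/2}$,

$$\Delta(h)\ge2\beta\operatorname{dist}(h,c)-4m_1/N-2\varepsilon. \tag{14}$$

Because $\varepsilon^2N\ge9n$, the probability that (13) fails, or that (14) fails for some run, is at most

$$(2^{n+1}+n+2)\,e^{-9n/2}\le2^{-n-2}.$$

*Step 1 finds a nearby word.* For every fixed $b$, each run independently has $\Delta(h)\le2\varepsilon$ with probability at least $\frac12$, by Theorem 3. Some run achieves this except with probability $2^{-n-2}$. For that run, (14) gives $\operatorname{dist}(h,c)\le4\varepsilon/\beta=\eta$.

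*Step 2 finds a nearby codeword.* Fix such an $h$. With probability at least $(1-\eta)^\ell\ge4^{-\eta\ell}$, all $\ell$ sampled coordinates lie in the set where $h=c$. Conditionally, they are independent and uniform on that set, and the linear system is solvable.

A codeword at distance more than $\zeta_0$ from $c$ differs from $c$ on at least a $\zeta_0-\eta\ge\zeta_0/2$ fraction of that set. So the conditional probability that any such codeword solves the system is at most $2^ne^{-\zeta_0\ell/2}\le\frac12$.

Each trial therefore records a codeword within $\zeta_0$ of $c$ with probability at least $4^{-\eta\ell}/2$. Some trial does so except with probability $e^{-(n+2)}$.

*Step 3 selects a nearby codeword.* The output minimizes $\Delta$ among the recorded codewords. By (13),

$$2\beta\operatorname{dist}(\hat c,c)-2\varepsilon\le\Delta(\hat c)\le2\zeta_0+2\varepsilon.$$

Hence $\operatorname{dist}(\hat c,c)\le(\zeta_0+2\varepsilon)/\beta\le\zeta$. The three failure probabilities sum to less than $2^{-n}$. ∎
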